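\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ER}{\exists\mathbb{R}}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cone}{cone}

\title{Affine fibers and the hardness of extension complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of computing the extension complexity of a rational polytope, that is, the least number of inequalities in a linear description with auxiliary variables. We prove that this problem is complete for the existential theory of the reals, and hence NP-hard, even when all vertices and all facets are given. We also construct a rational polytope all of whose smallest extended formulations have irrational coefficients. The corresponding statements are known for the nonnegative rank of arbitrary matrices. We carry them over to polytopes by attaching to each nonnegative matrix a polytope whose extension complexity, over any subfield of the reals, exceeds the nonnegative rank of the matrix by an explicit number. The polytope is built from lifts whose fibers vary affinely over the whole base, which lets us list all of its vertices and facets.
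\end{abstract}

\section{Introduction}

A polytope with many facets can be the projection of a polytope with few. The systematic study of such \emph{extended formulations} goes back to Yannakakis \cite{Yan}, who showed that their least size equals the nonnegative rank of the slack matrix of the polytope. We refer to \cite{CCZ} for an introduction, and to \cite{FMPTW,Rot17} for the exponential lower bounds obtained from this characterization.

Two basic questions about this parameter are how hard it is to compute, and whether irrational coefficients can reduce it. Both have been answered for the nonnegative rank of \emph{arbitrary} matrices. Vavasis \cite{Vav} proved that computing it is NP-hard. Shitov \cite{Shi16} proved completeness for the existential theory of the reals; see also the geometric treatment of Dobbins, Holmsen and Miltzow \cite{DHM}. Cohen and Rothblum \cite{CR} asked whether the nonnegative ranks of a rational matrix over $\Q$ and over $\R$ always agree. Counterexamples were found by Chistikov, Kiefer, Maru\v{s}i\'c, Shirmohammadi and Worrell \cite{CKMSW} and by Shitov \cite{Shi17}.

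These results do not apply to polytopes. An arbitrary nonnegative matrix describes a pair of nested polytopes, and it is a slack matrix only when the two coincide. By a theorem of Gouveia et al.\ \cite{GGKPRT}, this requires the columns to generate every nonnegative vector in their span. The constructions above exploit the room between the two polytopes. Closing that room adds rows or columns, possibly exponentially many, with no control on the nonnegative rank. To the best of our knowledge, it was not known whether extension complexity is even NP-hard to compute from the slack matrix, nor whether every rational polytope has a smallest formulation that is rational.

In this work we settle both questions. Our tool comes from the analysis of stochastic bilevel programs by Mu\~noz, Salas and Svensson \cite{MSS}, which rests on the fact that the fibers of a projection vary affinely on each cell of the \emph{chamber complex}. They use it to show that only chamber vertices need to be examined. We use it to design polytopes: each column of a given matrix is turned into a chamber vertex, and the columns are then coupled by lifts that create no further chambers.

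\subsection{Problem formulation}

Throughout, $\F$ is a subfield of $\R$. An extended formulation of a rational polytope $P$ over $\F$ is a description
\[
P=\{x\ :\ \exists y\text{ such that } Ax+By\le b,\ \ A'x+B'y=b'\}
\]
with all data in $\F$. Its size is the number of inequalities. We write $\xc_\F(P)$ for the least size, and $\xc(P):=\xc_\R(P)$.

The nonnegative rank $\rk_\F(S)$ of a nonnegative rational matrix $S$ is the least number of nonnegative rank-one matrices with entries in $\F$ whose sum is $S$. Suppose that $P$ is the convex hull of finitely many rational points $v$, and that it is defined within its affine hull by finitely many rational inequalities $g\ge0$. The matrix with entries $g(v)$ is a \emph{slack matrix} of $P$. Redundant points and inequalities are allowed.

\begin{theorem}[Yannakakis \cite{Yan}; see also \cite{FMPTW}]\label{thm:Yan}
If $P$ is a rational polytope of dimension at least one and $S$ is a slack matrix of $P$, then $\xc_\F(P)=\rk_\F(S)$.
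\end{theorem}

The theorem is usually stated for $\F=\R$. Its proof uses only Farkas' lemma, which holds over every ordered field.

We consider the following decision problem. The input is an integer $k$ and a rational polytope $P$, given by the complete list of its vertices and the complete list of its facets. The question is whether
\begin{equation}\label{eq:problem}
\xc(P)\le k .
\end{equation}

\begin{example}\label{ex:square}
A slack matrix of the square is
\[
Q=\begin{pmatrix}1&1&0&0\\0&1&1&0\\0&0&1&1\\1&0&0&1\end{pmatrix}.
\]
A nonnegative rank-one summand of $Q$ has at most two nonzero entries, so $\rk_\F(Q)=4$, although $Q$ has rank $3$. The row $(1,1,1,1)$ is the combination of the rows of $Q$ with coefficients $(t,1-t,t,1-t)$, for any $t\in[0,1]$. Thus an optimal factorization can contain a continuous choice. We will use such choices to encode real variables.\hfill$\Diamond$
\end{example}

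\subsection{Our contribution}

Our main result is the following.

\begin{theorem}\label{thm:main}
\begin{enumerate}
\item Problem \eqref{eq:problem} is $\ER$-complete. In particular, it is NP-hard.
\item There is a rational polytope $P$ such that $\xc_\F(P)=\xc(P)$ if and only if $\sqrt5\in\F$. In particular, $\xc_\Q(P)>\xc(P)$.
\end{enumerate}
\end{theorem}

Section \ref{sec:pre} contains the preliminaries. In Section \ref{sec:box} we study lifts of a cone whose fibers are boxes. We determine their slack matrices, and we show that, as far as nonnegative rank is concerned, lifting over a facet deletes the corresponding row at a fixed cost. Section \ref{sec:examples} gives examples of the difficulties that the construction has to avoid.

In Section \ref{sec:transfer} we prove a transfer theorem, which realizes the nonnegative rank of any matrix as an extension complexity, up to an explicit additive term. The polytope has linear size when the matrix has a bounded number of nonzero entries in each row and column. In Section \ref{sec:sparse} we show that nonnegative rank is already hard for such matrices, using a gadget of Shitov. We put the pieces together in Section \ref{sec:end}.

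\section{Preliminaries}\label{sec:pre}

We write $S(g,v)$ for the entry of a matrix $S$ in row $g$ and column $v$. For a set $H$ of rows, $S\setminus H$ is the matrix without these rows. The support of a row or column is the set of its nonzero positions.

The rank-one summands of a nonnegative factorization are called \emph{terms}. We will use the following fact constantly: if a term is nonzero somewhere in column $v$ and $S(g,v)=0$, then the term vanishes on all of row $g$. The same holds with rows and columns exchanged. In particular, $\rk_\F$ is additive on block-diagonal matrices. It is also unchanged by transposition, by repeating rows or columns, and by scaling them with positive rational numbers.

\subsection{Specific notation}

A \emph{described cone} is a pointed, full-dimensional cone $K\subseteq\R^d$, together with finite families $V$ of nonzero rational vectors and $G$ of nonzero rational linear forms, such that
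\[
K=\cone(V)=\{x\ :\ g(x)\ge0\ \ \forall g\in G\}.
\]
Its slack matrix is $S=(g(v))_{g\in G,\,v\in V}$. The dual cone $K^*$ is described by the generators $G$ and the forms $V$, and its slack matrix is $S^\top$.

The section $P(K):=\{x\in K:\sum_{g\in G}g(x)=1\}$ is a rational polytope of dimension $d-1$. A slack matrix of $P(K)$ is obtained by scaling the columns of $S$. Hence, by Theorem \ref{thm:Yan},
\begin{equation}\label{eq:cone}
\xc_\F(P(K))=\rk_\F(S)\qquad\text{whenever }d\ge2 .
\end{equation}

\subsection{The existential theory of the reals}

The class $\ER$ consists of the problems that reduce in polynomial time to deciding whether a system of polynomial equations and inequalities with integer coefficients has a real solution. It contains NP. We use the following complete problem.

\begin{theorem}[Abrahamsen, Adamaszek and Miltzow \cite{AAM}]\label{thm:etr}
It is $\ER$-complete to decide whether a system of equations of the forms
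\[
x=1,\qquad x+y=z,\qquad xy=1
\]
has a solution with all variables in $[1/2,2]$.
\end{theorem}

Solutions of such systems are always understood to lie in $[1/2,2]$.

\subsection{The chamber complex}

Let $D\subseteq\R^d\times\R^p$ be a polyhedron. The \emph{fiber} over $x\in\R^d$ is the set $\{y:(x,y)\in D\}$. The \emph{chamber} of $x$ is the intersection of those projections of faces of $D$ that contain $x$. For a polytope $D$, the fiber depends affinely on $x$ within each chamber, in the sense of Minkowski sums; see \cite[Section 3.1]{MSS}, which builds on \cite{RZ}. Consequently, $D$ is generated by the fibers over the vertices of the chambers.

We need two cases of this principle, both for cones, and we prove them directly. The first creates a single new chamber vertex.

\begin{lemma}\label{lem:Cd}
For $d\ge1$, the cone
\[
C_d:=\{(x,\tau)\in\R^d\times\R\ :\ x_i\ge0,\ \ x_i-\tau\ge0\quad (1\le i\le d)\}
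\]
is pointed and full-dimensional. It is generated by the vectors $\varepsilon_i:=(e_i,0)$, together with $\alpha:=(\mathbf 1,1)$ and $\pi:=(0,-1)$.
\end{lemma}

\begin{proof}
If $\pm(x,\tau)\in C_d$, then $x=0$ and $\tau=0$. The point $(\mathbf 1,0)$ is interior. The listed vectors belong to $C_d$. A point of $C_d$ with $\tau\ge0$ equals $\tau\alpha+\sum_i(x_i-\tau)\varepsilon_i$, and one with $\tau\le0$ equals $(-\tau)\pi+\sum_ix_i\varepsilon_i$.
\end{proof}

The fiber of $C_d$ over $x$ is $(-\infty,\min_ix_i]$. For $d\ge2$, the chambers subdivide the orthant at the ray of $\mathbf 1$, and $\alpha$ lies over this ray. The second case, in which the base is not subdivided at all, is the subject of the next section.

\section{Geometrical structure of box lifts}\label{sec:box}

\subsection{Affinity of the fiber map}

\begin{definition}\label{def:lift}
Let $K$ be a described cone and let $H\subseteq G$. The \emph{box lift} of $K$ over $H$ is
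\[
K[H]:=\{(x,y)\in K\times\R^H\ :\ 0\le y_g\le g(x)\ \ \forall g\in H\}.
\]
\end{definition}

When $H$ consists of one facet, this is the wedge of Klee and Walkup \cite{KW}. We also allow redundant forms in $H$. The corresponding operation on matrices is the following.

\begin{definition}\label{def:split}
Let $S$ be a nonnegative matrix and let $H$ be a set of its rows. For a column $v$, put $H(v):=\{g\in H:S(g,v)>0\}$. The \emph{split matrix} $S[H]$ has a column $(v,\sigma)$ for each $v$ and each $\sigma\in\{0,1\}^{H(v)}$, called a \emph{copy} of $v$. Its rows are as follows.
\begin{enumerate}
\item Each row $g\notin H$ is kept, with entry $S(g,v)$ in column $(v,\sigma)$.
\item Each row $g\in H$ is replaced by rows $g^0$ and $g^1$. The entry of $g^b$ in column $(v,\sigma)$ is $S(g,v)$ if $g\in H(v)$ and $\sigma_g=b$, and is zero otherwise.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:lift}
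If $K$ is a described cone with slack matrix $S$, then $K[H]$ is a described cone with slack matrix $S[H]$.
\end{lemma}

\begin{proof}
As forms we take those in $G\setminus H$ and, for $g\in H$,
\[
g^0(x,y):=g(x)-y_g,\qquad g^1(x,y):=y_g .
\]
They define $K[H]$, because $g^0+g^1=g$. The cone $K[H]$ is pointed, since $x=0$ forces $y=0$. It is full-dimensional, since every $g\in H$ is positive on the interior of $K$.

The fiber over $x\in K$ is the box $B(x)=\prod_{g\in H}[0,g(x)]$. Write $x=\sum_v\lambda_vv$ with $\lambda\ge0$. Since $g(v)\ge0$ for all $v$, we have $[0,g(x)]=\sum_v\lambda_v[0,g(v)]$. Taking products gives
\begin{equation}\label{eq:affine}
B(x)=\sum_{v\in V}\lambda_vB(v).\end{equation}
Hence every $(x,y)\in K[H]$ equals $\sum_v\lambda_v(v,y_v)$ with $y_v\in B(v)$. Each $y_v$ is a convex combination of vertices of $B(v)$. These vertices are indexed by $\sigma\in\{0,1\}^{H(v)}$, with coordinates $y_g=\sigma_g\,g(v)$ for $g\in H(v)$ and $y_g=0$ otherwise. So the corresponding points $(v,y)$ generate $K[H]$, and evaluating the forms on them gives $S[H]$.
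\end{proof}

Identity \eqref{eq:affine} says that the whole of $K$ behaves as one chamber. However much the forms in $H$ overlap, every extreme ray of the lift lies over a generator of $K$.

\subsection{Nonnegative rank of a split matrix}

A row of a matrix is \emph{undominated} if it is nonzero and its support is not contained in the support of any other row. We use the same word for columns.

\begin{lemma}\label{lem:one}
If $g$ is an undominated row of $S$, then
\[
\rk_\F(S[\{g\}])=\rk_\F(S\setminus\{g\})+2 .
\]
\end{lemma}

\begin{proof}
Removing $g^0$ and $g^1$ from $S[\{g\}]$ leaves $S\setminus\{g\}$ with some columns repeated. Using one term for each of the two rows gives the upper bound.

For the lower bound, take a factorization of $S[\{g\}]$ with $r$ terms. For $b\in\{0,1\}$, let $W_b$ be the support of $g^b$, and let $T_b$ be the set of terms that are nonzero in row $g^b$. The sets $W_0$ and $W_1$ are nonempty and disjoint, and a term in $T_b$ vanishes outside the columns $W_b$. So $T_0$ and $T_1$ are nonempty and disjoint as well.

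Delete the rows $g^0,g^1$ and the columns $W_1$. What remains is $S\setminus\{g\}$, and all terms of $T_1$ have become zero. If $|T_1|\ge2$, we have factored $S\setminus\{g\}$ with at most $r-2$ terms. The case $|T_0|\ge2$ is symmetric.

Suppose now that $|T_0|=|T_1|=1$. The term in $T_0$ accounts for the whole row $g^0$, so it is nonzero in every column of $W_0$. It vanishes on $g^1$. If it were nonzero in a row $f$ of $S\setminus\{g\}$, then $f$ would be positive on all of $W_0$, and the support of $g$ would be contained in that of $f$. This is excluded. Hence the deletion above annihilates both terms, and again at most $r-2$ remain.
\end{proof}

\begin{theorem}\label{thm:split}
If every row in $H$ is undominated in $S$, then
\[
\rk_\F(S[H])=\rk_\F(S\setminus H)+2|H| .
\]
\end{theorem}

\begin{proof}
We argue by induction on $|H|$, the empty case being trivial. Fix $g\in H$ and put $H'=H\setminus\{g\}$, so that $S[H]=(S[H'])[\{g\}]$.

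The row $g$ is undominated in $S[H']$. Indeed, any other row of $S[H']$ comes from a row $f\ne g$ of $S$. There is a column $v$ with $S(g,v)>0=S(f,v)$, and on every copy of $v$ the row $g$ is positive while the other row vanishes. By Lemma \ref{lem:one},
\[
\rk_\F(S[H])=\rk_\F\big(S[H']\setminus\{g\}\big)+2=\rk_\F\big((S\setminus\{g\})[H']\big)+2 .
\]
The rows in $H'$ remain undominated in $S\setminus\{g\}$, so the induction hypothesis concludes the proof.
\end{proof}

Thus $S[H]$ is a slack matrix whenever $S$ is one, yet its nonnegative rank measures $S\setminus H$, which need not be. Applying the theorem to the dual cone deletes columns in the same way.

\section{Some illustrative examples}\label{sec:examples}

It is tempting to complete a given matrix to a slack matrix in an arbitrary way and then delete the additions by Theorem \ref{thm:split}. The following examples show two obstacles.

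\begin{example}[Dominated rows cannot be deleted]
Let $S$ have the rows $g=(1,0)$, $(0,1)$ and $(1,1)$. Then $S[\{g\}]$ has the rows
\[
(1,0,0),\quad(0,1,0),\quad(0,0,1),\quad(1,1,1).
\]
Its nonnegative rank is $3$, whereas $\rk_\F(S\setminus\{g\})+2=4$. The terms spent on $g^0$ and $g^1$ have been reused in the last row. We must therefore make the rows and columns that we keep as extreme as those that we delete.\hfill$\Diamond$
\end{example}

\begin{example}[Overlapping subdivisions create many vertices]\label{ex:tree}
Lemma \ref{lem:Cd} turns a nonnegative vector into an extreme ray. Suppose that we do this for several vectors in the same orthant, say for $e_u+e_v$ as $uv$ runs over the edges of a graph. We obtain the cone
\[
\{(x,\tau)\ :\ x\ge0,\ \ \tau_{uv}\le x_u,\ \ \tau_{uv}\le x_v\ \text{ for all edges }uv\}.
\]
Let $U$ be a nonempty connected set of nodes, let $x$ be its indicator vector, and let $\tau_{uv}=\min(x_u,x_v)$. The constraints that are tight at this point determine it up to scaling, so it spans an extreme ray. There are exponentially many such rays already for complete binary trees.\hfill$\Diamond$
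\end{example}

To avoid the second obstacle, we give each column its own coordinates. The different columns then interact only through box lifts.

\section{From matrices to polytopes}\label{sec:transfer}

Let $M$ be a nonnegative rational $m\times n$ matrix. Let $E$ be the set of positions $(i,j)$ of its nonzero entries, and let $d_j$ be the number of nonzero entries in column $j$. We assume that $M$ has no zero row and that $d_j\ge2$ for all $j$. Any nonzero matrix can be brought to this form, without changing $\rk_\F$, by removing zero rows and columns and repeating every row.

\begin{theorem}\label{thm:transfer}
There is a rational polytope $P_M$ such that, for every subfield $\F$ of $\R$,
\[
\xc_\F(P_M)=\rk_\F(M)+c(M),\qquad c(M):=7|E|+2\sum_{j=1}^n\big(4^{d_j}-2^{d_j}+1\big).
\]
Moreover, fix $\Delta$. If every row and column of $M$ has at most $\Delta$ nonzero entries, then $P_M$ has $O(|E|)$ vertices and facets, and they can be listed in polynomial time.
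\end{theorem}

\subsection{The construction}

\paragraph{The base.} Let $K_0:=C_{d_1}\times\dots\times C_{d_n}$, with coordinates $x_e$ for $e\in E$ and $\tau_j$ for $1\le j\le n$. The factor $C_{d_j}$ uses $\tau_j$ and the coordinates $x_{(i,j)}$. By Lemma \ref{lem:Cd}, $K_0$ is generated by vectors $\varepsilon_e$, $\alpha_j$ and $\pi_j$. We describe it by the forms
\[
x_e,\qquad h_e:=x_e-\tau_j\quad\text{for }e=(i,j)\in E,
\]
to which we add the redundant forms
\[
\mu_i:=\sum_{j:\,(i,j)\in E}M(i,j)\,x_{(i,j)},\qquad 1\le i\le m .
\]
Let $S_0$ be the slack matrix. Its nonzero entries are the following, where $e=(i,j)$ runs over $E$:
\begin{equation}\label{eq:S0}
\begin{array}{c|ccc}
&\alpha_j&\varepsilon_e&\pi_j\\\hline
\mu_i&M(i,j)&M(i,j)&\\
x_e&1&1&\\
h_e&&1&1
\end{array}
\end{equation}
The matrix $M$ appears in the rows $\mu_i$ and the columns $\alpha_j$.

\paragraph{The first lift.} Let $X$ be the set of all rows $x_e$, and let $H$ consist of $X$ and all rows $\mu_i$. Put $K_1:=K_0[H]$. By Lemma \ref{lem:lift}, its slack matrix is $S_1:=S_0[H]$.

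Call a column of $S_1$ \emph{kept} if it is
\begin{enumerate}
\item a copy $(\alpha_j,\sigma)$ with $\sigma_{\mu_i}=1$ for all $i$ such that $(i,j)\in E$, or
\item a copy $(\varepsilon_{(i,j)},\sigma)$ with $\sigma_{\mu_i}=0$.
\end{enumerate}
No condition is imposed on the entries $\sigma_{x_e}$. Let $Z$ be the set of all other columns. It contains $(2^{d_j}-1)2^{d_j}$ copies of each $\alpha_j$, two copies of each $\varepsilon_e$, and the only copy of each $\pi_j$. Thus
\begin{equation}\label{eq:Z}
|Z|=2|E|+\sum_{j=1}^n\big(4^{d_j}-2^{d_j}+1\big).
\end{equation}

\paragraph{The second lift.} The columns of $S_1$ are the forms that describe $K_1^*$. We put
\[
K_2:=K_1^*[Z],\qquad P_M:=P(K_2).
\]
By Lemma \ref{lem:lift}, the slack matrix of $K_2$ is $S_2:=S_1^\top[Z]$.

\subsection{Computation of the extension complexity}

\begin{lemma}\label{lem:undom}
Every column of $S_1$ is undominated.
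\end{lemma}

\begin{proof}
We read the supports from \eqref{eq:S0}.

A copy of $\varepsilon_e$, with $e=(i,j)$, has a support of the form $\{\mu_i^a,x_e^b,h_e\}$. Only copies of $\varepsilon_e$ are nonzero both on $h_e$ and on $x_e^b$, and the pair $(a,b)$ determines the copy.

The support of a copy of $\alpha_j$ contains a row $x_e^b$ for each of the $d_j\ge2$ positions $e$ in column $j$. Only copies of $\alpha_j$ meet two of these rows. Distinct copies have distinct supports of equal size.

Finally, the support of $\pi_j$ consists of $d_j\ge2$ rows $h_e$, and no other column meets two of them.
\end{proof}

\begin{lemma}\label{lem:kept}
The submatrix of $S_1$ formed by the kept columns has nonnegative rank $\rk_\F(M)+3|E|$ over $\F$.
\end{lemma}

\begin{proof}
This submatrix is $T[X]$, where $T$ has the columns $\alpha_j$ and $\varepsilon_e$ and the following nonzero entries, for $e=(i,j)\in E$:
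\[
\begin{array}{c|cc}
&\alpha_j&\varepsilon_e\\\hline
\mu_i^1&M(i,j)&\\
\mu_i^0&&M(i,j)\\
h_e&&1\\
x_e&1&1
\end{array}
\]
The row $x_e$ has support $\{\alpha_j,\varepsilon_e\}$. The other rows that are nonzero on $\varepsilon_e$ are $\mu_i^0$ and $h_e$, and both vanish on $\alpha_j$. So $x_e$ is undominated in $T$, and Theorem \ref{thm:split} gives
\[
\rk_\F(T[X])=\rk_\F(T\setminus X)+2|E| .
\]
The matrix $T\setminus X$ is block diagonal. One block is $M$. The other has $|E|$ columns and contains the identity matrix of order $|E|$, so its nonnegative rank is $|E|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
By Lemma \ref{lem:undom}, Theorem \ref{thm:split} applies to the rows $Z$ of $S_1^\top$. Together with \eqref{eq:cone} and Lemma \ref{lem:kept}, this yields
\[
\xc_\F(P_M)=\rk_\F(S_2)=\rk_\F(S_1^\top\setminus Z)+2|Z|=\rk_\F(M)+3|E|+2|Z| .
\]
By \eqref{eq:Z}, the right-hand side is $\rk_\F(M)+c(M)$.

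Now assume the bound $\Delta$ on the rows and columns of $M$. The matrix $S_1$ has $2m+3|E|$ rows and at most $(4^\Delta+1)n+4|E|$ columns, and $m,n\le|E|$. Each of its rows has at most $L:=\Delta(4^\Delta+2)$ nonzero entries. Hence $K_2$ has at most $2^L(2m+3|E|)$ generators, and at most twice as many forms as $S_1$ has columns. Both lists are written down explicitly in the proof of Lemma \ref{lem:lift}. Normalizing the generators and removing redundancies by linear programming gives the vertices and facets of $P_M$ in polynomial time.
\end{proof}

\section{Hardness for sparse matrices}\label{sec:sparse}

To apply Theorem \ref{thm:transfer} in polynomial time, we need hard instances with boundedly many nonzero entries in each row and column. The gadget \eqref{eq:gadget} below is due to Shitov, and we also follow him in expressing arithmetic through the ranks of small blocks \cite{Shi16,Shi17}. We give a complete proof of the sparse version that we need.

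\begin{theorem}\label{thm:sparse}
Given a system $\Phi$ as in Theorem \ref{thm:etr}, one can compute in polynomial time an integer $r$ and a matrix $M_\Phi$ with entries in $\{0,1,3/2,2\}$ such that:
\begin{enumerate}
\item each row and each column of $M_\Phi$ has between $2$ and $33$ nonzero entries;
\item for every subfield $\F$ of $\R$ we have $\rk_\F(M_\Phi)\ge r$, with equality if and only if $\Phi$ has a solution in $\F$.
\end{enumerate}
\end{theorem}

\subsection{The construction}

\paragraph{Normal form.} Replace each equation $x=1$ by $x\cdot x=1$. Then replace each occurrence of a variable by a new variable of its own. If $x'$ and $x''$ stand for consecutive occurrences of the same variable, introduce a further variable $y$ and the equations $x'y=1$ and $yx''=1$. The interval $[1/2,2]$ is closed under inversion, so solvability in $\F$ is unaffected.

The three variables of an \emph{addition} $x+y=z$ form a \emph{group}, and every other variable forms a group by itself. Each variable now occurs in at most one addition and in at most three \emph{inversions} $xy=1$. The two variables of an inversion lie in different groups. For each inversion we add an auxiliary variable $u$, again in a group by itself.

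\paragraph{The template.} For an assignment $\xi$ of values to all variables, we define a matrix $N(\xi)$. It has one row for each group, and we write $R(v)$ for the row of the group of $v$. Each equation has its own columns, which we call its \emph{block}. An addition $x+y=z$ has three columns and two extra rows $a_1,a_2$. An inversion $xy=1$ with auxiliary variable $u$ has two columns. The nonzero entries in these columns are, respectively,
\begin{equation}\label{eq:blocks}
\begin{array}{c|ccc}
&1&2&3\\\hline
a_1&1&0&1\\
a_2&0&1&1\\
R(x)&\xi_x&\xi_y&\xi_z
\end{array}
\qquad\qquad
\begin{array}{c|cc}
&1&2\\\hline
R(u)&\xi_u&1\\
R(x)&\xi_x&1\\
R(y)&1&\xi_y
\end{array}
\end{equation}
Let $J_v$ be the set of columns in which $\xi_v$ appears. It is nonempty and contains at most one column of each block. All appearances of $\xi_v$ are in the row $R(v)$.

\paragraph{The matrix.} Start from $N(\xi)$ with all $\xi_v=2$. For each variable $v$, append four rows $\rho^v_1,\dots,\rho^v_4$ and four columns $c^v_1,\dots,c^v_4$, with entries
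\begin{equation}\label{eq:gadget}
\begin{array}{c|c|cccc}
&J_v&c^v_1&c^v_2&c^v_3&c^v_4\\\hline
R(v)&2\ \cdots\ 2&3/2&3/2&3/2&3/2\\\hline
\rho^v_1&1\ \cdots\ 1&1&1&0&0\\
\rho^v_2&0\ \cdots\ 0&0&1&1&0\\
\rho^v_3&0\ \cdots\ 0&0&0&1&1\\
\rho^v_4&0\ \cdots\ 0&1&0&0&1
\end{array}
\end{equation}
The new rows and columns vanish elsewhere. The result is $M_\Phi$, and we put
\[
r:=4\cdot\#\text{variables}+2\cdot\#\text{additions}+\#\text{inversions},
\]
where the auxiliary variables are counted.

The row of a group has at most $12$ nonzero entries in the appended columns, $3$ in addition blocks and $18$ in inversion blocks. Every other row has at most $6$ nonzero entries, and every column at most $5$. Each row and column has at least two. This proves the first assertion of Theorem \ref{thm:sparse}.

\subsection{Correctness}

We \emph{mark} $r$ nonzero entries of $M_\Phi$: the entries $(\rho^v_k,c^v_k)$, the entries $(a_1,1)$ and $(a_2,2)$ of each addition, and the entry $(R(u),2)$ of each inversion.

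\begin{lemma}\label{lem:fool}
No term of a nonnegative factorization of $M_\Phi$ is nonzero at two marked entries. Hence $\rk_\F(M_\Phi)\ge r$.
\end{lemma}

\begin{proof}
It suffices to show that, for two marked entries $(i,j)$ and $(i',j')$, one of the entries $(i,j')$ and $(i',j)$ of $M_\Phi$ is zero. Within one gadget or one addition, this is visible in \eqref{eq:gadget} and \eqref{eq:blocks}. The rows $\rho^v_k$ vanish on the appended columns of other variables. The rows $a_1$, $a_2$ and $R(u)$ vanish on all other blocks and on all appended columns, except that $R(u)$ is nonzero on the columns $c^u_k$. In this last case, the rows $\rho^u_k$ vanish on column $2$ of the inversion, because $J_u$ consists of column $1$.
\end{proof}

\begin{proposition}\label{prop:complete}
If $\Phi$ has a solution in $\F$, then $\rk_\F(M_\Phi)=r$.
\end{proposition}

\begin{proof}
Let $\xi$ solve the normal form, with $\xi_u:=\xi_x$ for each inversion $xy=1$, and let $t_v:=2-\xi_v\in[0,3/2]$. For each $v$ and $k$, take the term whose row $\rho^v_k$ agrees with that of $M_\Phi$, whose row $R(v)$ is a multiple of it, and which vanishes elsewhere. The multiple is $t_v$ for odd $k$ and $3/2-t_v$ for even $k$. As in Example \ref{ex:square}, these terms account exactly for all appended rows and columns, and subtracting them leaves $N(\xi)$.

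In an addition block, the last row is $\xi_xa_1+\xi_ya_2$, so two terms suffice. An inversion block has rank one. The total number of terms is $r$.
\end{proof}

\begin{proposition}\label{prop:sound}
If $\rk_\F(M_\Phi)=r$, then $\Phi$ has a solution in $\F$.
\end{proposition}

\begin{proof}
Fix a factorization over $\F$ with $r$ terms. By Lemma \ref{lem:fool}, each term is nonzero at exactly one marked entry, and each marked entry belongs to exactly one term. We call a term a \emph{$v$-term} if its marked entry is one of the $(\rho^v_k,c^v_k)$, and a \emph{block term} otherwise.

\smallskip
\emph{Step 1: the $v$-terms.} Consider the submatrix in the rows $\rho^v_k$ and the columns $c^v_k$, which is the matrix $Q$ of Example \ref{ex:square}. A term that is nonzero on it is supported in the rectangle displayed in \eqref{eq:gadget}. This rectangle contains no marked entries other than the $(\rho^v_k,c^v_k)$. So $Q$ is covered by the four $v$-terms alone.

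Each term covers at most two of the eight nonzero entries of $Q$, and these two lie in a common row or column. The eight entries form a cycle under this adjacency, and the cycle has two perfect matchings. Therefore either each $v$-term covers one column of $Q$, or each covers one row.

A term that is nonzero in a column of $J_v$ vanishes on $\rho^v_2$, $\rho^v_3$ and $\rho^v_4$. So in the first case the $v$-terms vanish on $J_v$. In the second case, only the term covering row $\rho^v_1$ of $Q$ can be nonzero on $J_v$. Its entry at $(\rho^v_1,c^v_1)$ is $1$. Let $p_j\le1$ be its entry at $(\rho^v_1,j)$ for $j\in J_v$, and let $t_v\le3/2$ be its entry at $(R(v),c^v_1)$. Since the term has rank one, its entry at $(R(v),j)$ is $t_vp_j$. In both cases, the $v$-terms contribute at most $3/2$ to each entry $(R(v),j)$ with $j\in J_v$.

\smallskip
\emph{Step 2: every block term is nonzero in two columns of its block.} In an addition, a term that meets $a_1$ or $a_2$ is supported on the columns of the block, so it is one of the two terms of that block. The term marked at $(a_1,1)$ vanishes on $a_2$, and the term marked at $(a_2,2)$ vanishes on $a_1$. Each of them therefore covers a whole row, including column $3$.

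In an inversion, a term that meets $R(u)$ is supported on the two columns of the block and the columns $c^u_k$. So it is a $u$-term or the term of the block. By Step 1, the $u$-terms contribute less than $2$ to the entry $(R(u),1)$. Hence the block term is nonzero in column $1$ as well as in column $2$.

\smallskip
\emph{Step 3: reading off the solution.} No set $J_v$ contains two columns of one block. By Step 2, all block terms therefore vanish on the rows $\rho^v_1$. So do the terms of variables other than $v$. The entries $(\rho^v_1,j)$ with $j\in J_v$ must then be covered by the $v$-terms. This forces the second case of Step 1, with $p_j=1$ for all $j\in J_v$.

Thus the $v$-terms contribute the same amount $t_v$ to every entry $(R(v),j)$ with $j\in J_v$, and nothing to the other entries of the template. Put $\xi_v:=2-t_v\in\F\cap[1/2,2]$. On the rows and columns of the template, the block terms sum to $N(\xi)$. Each of them vanishes on the other blocks, because $a_1$, $a_2$ and $R(u)$ do. It follows that an addition block of $N(\xi)$ has rank at most two, which means $\xi_x+\xi_y=\xi_z$. Likewise, an inversion block has rank one, which gives $\xi_x\xi_y=1$.
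\end{proof}

Lemma \ref{lem:fool} and Propositions \ref{prop:complete} and \ref{prop:sound} complete the proof of Theorem \ref{thm:sparse}.

\section{Main results and conclusion}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Given a system $\Phi$, let $P:=P_{M_\Phi}$ and $k:=r+c(M_\Phi)$. By Theorems \ref{thm:transfer} and \ref{thm:sparse}, the vertices and facets of $P$ and the integer $k$ can be computed in polynomial time. Moreover, for every $\F$,
\begin{equation}\label{eq:final}
\xc_\F(P)\ge k,\quad\text{with equality if and only if $\Phi$ has a solution in $\F$.}
\end{equation}

1. Taking $\F=\R$ in \eqref{eq:final} and using Theorem \ref{thm:etr} shows that problem \eqref{eq:problem} is $\ER$-hard. For membership, compute the slack matrix $S$ from the two lists. If $k$ is at least the number of facets, the answer is yes. Otherwise, by Theorem \ref{thm:Yan}, the question is whether $S=UW$ for nonnegative matrices $U$ and $W$ of inner dimension $k$. This is a polynomial system of polynomial size.

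2. Let $\Phi$ be the system $w=1$, $y+w=x$, $xy=1$. Its only solution in $[1/2,2]$ has $x=(\sqrt5+1)/2$ and $y=(\sqrt5-1)/2$. The claim follows from \eqref{eq:final}.
\end{proof}

Since both lists are produced, the problem is also $\ER$-hard when the polytope is given by its vertices alone or by its facets alone. Furthermore, the loss caused by insisting on rational coefficients is not bounded by an additive constant.

\begin{corollary}
There are $\delta>0$ and rational polytopes $P_1,P_2,\dots$ with $\xc(P_\ell)\to\infty$ and
\[
\xc_\Q(P_\ell)\ge(1+\delta)\,\xc(P_\ell)\qquad\text{for all }\ell .
\]
\end{corollary}

\begin{proof}
Let $\Phi$ and $k$ be as in the second part of the preceding proof. Apply Theorem \ref{thm:transfer} to the block-diagonal matrix with $\ell$ copies of $M_\Phi$. Both $\rk_\F$ and $c$ are additive over the blocks. The resulting polytope therefore has $\xc(P_\ell)=\ell k$ and $\xc_\Q(P_\ell)\ge\ell(k+1)$, and we take $\delta=1/k$.
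\end{proof}

We finish with the limits of these results. Our polytopes have linear size, but the constant is doubly exponential in $\Delta$, so the construction does not give small examples. Their dimension grows with the input, and we say nothing about fixed dimension. We do not obtain $0/1$ polytopes, so the rationality question for that class is not answered here. Finally, the additive term $c(M)$ is at least as large as $\rk_\F(M)$. Large approximation gaps for nonnegative rank therefore do not pass through Theorem \ref{thm:transfer}, and it would be interesting to know whether extension complexity can be approximated within a constant factor.

\begin{thebibliography}{99}

\bibitem{AAM} M.~Abrahamsen, A.~Adamaszek and T.~Miltzow. The art gallery problem is $\exists\mathbb{R}$-complete. \emph{J. ACM}, 69(1), 2022.

\bibitem{CKMSW} D.~Chistikov, S.~Kiefer, I.~Maru\v{s}i\'c, M.~Shirmohammadi and J.~Worrell. Nonnegative matrix factorization requires irrationality. \emph{SIAM J. Appl. Algebra Geom.}, 1(1), 2017.

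\bibitem{CR} J.~E. Cohen and U.~G. Rothblum. Nonnegative ranks, decompositions, and factorizations of nonnegative matrices. \emph{Linear Algebra Appl.}, 190, 1993.

\bibitem{CCZ} M.~Conforti, G.~Cornu\'ejols and G.~Zambelli. Extended formulations in combinatorial optimization. \emph{4OR}, 8(1), 2010.

\bibitem{DHM} M.~G. Dobbins, A.~Holmsen and T.~Miltzow. A universality theorem for nested polytopes. arXiv:1908.02213, 2019.

\bibitem{FMPTW} S.~Fiorini, S.~Massar, S.~Pokutta, H.~R. Tiwary and R.~de Wolf. Exponential lower bounds for polytopes in combinatorial optimization. \emph{J. ACM}, 62(2), 2015.

\bibitem{GGKPRT} J.~Gouveia, R.~Grappe, V.~Kaibel, K.~Pashkovich, R.~Z. Robinson and R.~R. Thomas. Which nonnegative matrices are slack matrices? \emph{Linear Algebra Appl.}, 439(10), 2013.

\bibitem{KW} V.~Klee and D.~W. Walkup. The $d$-step conjecture for polyhedra of dimension $d<6$. \emph{Acta Math.}, 117, 1967.

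\bibitem{MSS} G.~Mu\~noz, D.~Salas and A.~Svensson. Exploiting the polyhedral geometry of stochastic linear bilevel programming. arXiv preprint, 2022. Short version in \emph{IPCO 2023}.

\bibitem{RZ} J.~Rambau and G.~M. Ziegler. Projections of polytopes and the generalized Baues conjecture. \emph{Discrete Comput. Geom.}, 16(3), 1996.

\bibitem{Rot17} T.~Rothvoss. The matching polytope has exponential extension complexity. \emph{J. ACM}, 64(6), 2017.

\bibitem{Shi16} Y.~Shitov. A universality theorem for nonnegative matrix factorizations. arXiv:1606.09068, 2016.

\bibitem{Shi17} Y.~Shitov. The nonnegative rank of a matrix: hard problems, easy solutions. \emph{SIAM Rev.}, 59(4), 2017.

\bibitem{Vav} S.~A. Vavasis. On the complexity of nonnegative matrix factorization. \emph{SIAM J. Optim.}, 20(3), 2009.

\bibitem{Yan} M.~Yannakakis. Expressing combinatorial optimization problems by linear programs. \emph{J. Comput. System Sci.}, 43(3), 1991.

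\end{thebibliography}

\end{document}
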